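\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
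\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Derlog}{Derlog}
\DeclareMathOperator{\Hilb}{Hilb}

\begin{document}

\title[Mond's conjecture in corank two]
{Logarithmic forms on images of stable maps and Mond's conjecture in corank two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For an $\cA$-finite map-germ from $\bC^n$ to $\bC^{n+1}$, Mond's conjecture bounds the $\cA_e$-codimension by the image Milnor number, with equality in the weighted homogeneous case. We determine the dimensions in which it holds for germs of corank two: it is true for $n\le 7$ and false for every $n\ge 8$. On the other hand, it holds for all $n$ if the local algebras of the germ are quotients of $\bC\{x_1,x_2\}/(x_1x_2)$, as is the case for a general corank two $2$-jet. The proofs reduce the problem, by means of a volume form, to the depth of the modules of logarithmic forms along the image of a stable map, and study these modules on Hilbert schemes of points in the plane.
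\end{abstract}

\maketitle

\section*{Introduction}

This paper deals with a $\mu\ge\tau$ problem for parametrized hypersurfaces. Let $f:(\bC^n,S)\to(\bC^{n+1},0)$, with $S$ finite, be an $\cA$-finite holomorphic map-germ. Two numbers measure its instability. One is the codimension $\cod(\cA_e,f)$, the number of parameters of a miniversal unfolding. The other is the image Milnor number $\mu_I(f)$: the image of a stable perturbation of $f$ is homotopy equivalent to a wedge of $\mu_I(f)$ spheres of dimension $n$. Mond \cite{Mo1} conjectured that in Mather's nice dimensions, that is for $n\le 14$,
\begin{equation}\tag{M}
\cod(\cA_e,f)\le\mu_I(f),\quad\text{with equality if $f$ is weighted homogeneous.}
\end{equation}
We consider germs of corank at most two. This means that the local algebras $\cO_{\bC^n,x}/f^*\fm$, $x\in S$, have embedding dimension at most two.

One step of our argument resembles a construction of Domitrz and Rieger \cite{DR}. To count volume-preserving moduli, they contract the vector fields tangent to a variety with a volume form. These vector fields then become one term of a subcomplex of the de Rham complex, on which an Euler field acts. For a hypersurface $X=\{G=0\}$ the forms in question are those $\alpha$ for which $G$ divides $dG\wedge\alpha$. They make up the modules $G\cdot\Omega^p(\log X)$. The moduli problem of \cite{DR} involves only the two top degrees. We apply a similar identification to all exterior powers of the module of liftable vector fields of a stable unfolding of $f$, with $X$ the image of that unfolding. It turns out that (M) is governed by the forms of \emph{low} degree, namely by the inequalities
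\begin{equation}\tag{T}
\pd\Omega^p(\log X)\le p
\end{equation}
for the projective dimension, in the range $p\le n-1$.

Our results are the following.

(1) Call $f$ \emph{of nodal type} if each of its local algebras is a quotient of $\bC\{x_1,x_2\}/(x_1x_2)$. At a point of corank two this says that the ideal of the local algebra contains a Morse function, which fails only in codimension five among corank two $2$-jets. \emph{Germs of nodal type satisfy {\rm(M)}, for every $n$} (Corollary \ref{cor-nodal}).

(2) \emph{All germs of corank at most two with $n\le 7$ satisfy {\rm(M)}} (Corollary \ref{cor-seven}).

(3) \emph{For every $n\ge 8$ there is an $\cA$-finite weighted homogeneous germ $f:(\bC^n,0)\to(\bC^{n+1},0)$ of corank two with $\cod(\cA_e,f)>\mu_I(f)$} (Theorem \ref{counter}).

Thus Mond's conjecture holds in corank two precisely for $n\le7$. The germs in (1) and (3) have stable perturbations also for $n\ge15$, so that $\mu_I$ keeps its meaning. The germs in (3) have the local algebra $\bC[x_1,x_2]/(x_1^2x_2,\,x_1x_2^2,\,x_1^3+x_2^3)$, and the failure of (M) comes from the triple point space.

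The paper is arranged as follows.

\S 1. {\em Earlier work}: the known cases of (M) and the sources of our methods.

\S 2. {\em The module $M$ and logarithmic forms}: (T) for $p\le n-1$ implies (M), and a failure of (T) of a particular kind produces torsion (Theorem \ref{criterion}).

\S 3. {\em Residues and the Hilbert schemes $H_k$}: iterated residues filter $\Omega^p(\log X)$, and the graded pieces are direct images of vector bundles on relative Hilbert schemes (Theorem \ref{extend}).

\S 4. {\em Germs of nodal type}: (T) holds for all $p$, by a degree count on a chain of rational curves.

\S 5. {\em Forms of degree at most six}: (T) holds for $p\le6$ for all stable germs of corank at most two.

\S 6. {\em A stable image for which {\rm(T)} fails}: the failure occurs for $p=7$.

\S 7. {\em Germs of corank two with $\cod(\cA_e,f)>\mu_I(f)$}: the counterexamples are sections of the stable germ of \S 6.

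\section{Earlier work}

\subsection{Results on map-germs}

For maps to a space of the same or lower dimension, the analogue of (M) is a theorem of Damon and Mond \cite{DM}. Its proof rests on the freeness of the discriminant of a stable map. Images of stable maps are in general not free divisors. The conjecture was proved for $n=1$ by Mond \cite{Mo2}, and for $n=2$ by de Jong and van Straten \cite{JS} and Mond \cite{Mo1}. It is also known for fold maps \cite{Ho} and for corank one germs of codimension one \cite{CMW}. Recently Rim\'anyi \cite{Ri} proved it for corank one germs $(\bC^3,0)\to(\bC^4,0)$. In corank two and dimension $n\ge3$ it has been checked on examples by Alt\i nta\c s Sharland \cite{AS1}, who reports in \cite{AS2} that some expected it to hold only up to corank two.

Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort-Sanchis \cite{FNP} showed that (M) follows from the Cohen--Macaulay property of a relative Jacobian module, and is equivalent to it for weighted homogeneous germs. This is the module $M$ of \S 2. In \cite{DR} the conjecture appears only as a hypothesis in a formula for the volume-preserving codimension. For general facts on stable and $\cA$-finite germs we refer to \cite{MN}.

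\subsection{Results on logarithmic forms and Hilbert schemes}

Logarithmic forms along singular divisors are due to K.~Saito \cite{Sa}. A divisor satisfying (T) for all $p$ is called \emph{tame}. For hyperplane arrangements, tameness is known to give Cohen--Macaulay critical sets \cite{CDFV}, and Theorem \ref{criterion} follows the same pattern. The filtration of \S 3 is modelled on Deligne's weight filtration \cite{De} and on the use of alternating cohomology of multiple point spaces by Goryunov and Mond \cite{GM}.

We use Stapleton's description \cite{St} of the logarithmic vector fields on the Hilbert scheme of a surface. The chain of lines in \S 4 is the punctual Hilbert scheme of a node, studied by Ran \cite{Ra}. Induction over nested Hilbert schemes, as in \S 5, is a familiar device, see \cite{ES,Ha}. The passage from $n=8$ to larger $n$ in \S 7 is a form of augmentation, compare \cite{CMW,AS1}.

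\section{The module $M$ and logarithmic forms}

Let $F:Z\to Y$ be a small representative of a stable unfolding of $f$, with parameters $u=(u_1,\dots,u_r):Y\to\bC^r$ and members $f_u$. Put $N=\dim Y=n+1+r$. Let $X=\{G=0\}$ be the image of $F$, with $G$ reduced. The module $\Derlog(X)$ of vector fields tangent to $X$ is also the module of liftable vector fields.

We may assume that there is a vector field $\epsilon$ with $\epsilon G=G$: replace $F$ by $F\times{\rm id}_{\bC}$ and $G$ by $e^tG$. If $f$ is weighted homogeneous we proceed differently. We take $F$ weighted homogeneous, allowing parameters of weight $\le 0$, with Euler field $\eta$ in the target. Then $\eta G=hG$, and restriction to $u=0$ shows that $h(0)\ne0$. The field $\epsilon=\eta/h$ satisfies
\begin{equation}\label{euler}
\epsilon u_i\in(u_1,\dots,u_r),\qquad i=1,\dots,r .
\end{equation}
In either case $\Derlog(X)=\cD\oplus\cO_Y\epsilon$, where $\cD=\{\delta:\delta G=0\}$. We set
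\[
M=\coker\,(du:\cD\to\cO_Y^r).
\]

\begin{defn}
The germ $f$ is \emph{admissible} if $f_u$ is locally stable for general $u$, and if the local algebras of all stable germs of the maps $f_u$ are weighted homogeneous.
\end{defn}

Every $\cA$-finite germ with $n\le14$ is admissible \cite{Ma}. The next proposition is essentially contained in \cite{DM,FNP}. We write $\cO_r$ for the local ring of the parameter space.

\begin{prop}\label{module}
Let $f$ be admissible.

(i) $M$ is a finite $\cO_r$-module, so its support has codimension at least $n+1$.

(ii) The rank of $M$ over $\cO_r$ is $\mu_I(f)$, and every element of $M$ supported in $X$ is an $\cO_r$-torsion element.

(iii) $\cod(\cA_e,f)\le\dim M/uM$, with equality if \eqref{euler} holds.

Hence $f$ satisfies {\rm(M)} if $M$ is free over $\cO_r$. If \eqref{euler} holds and $M$ has $\cO_r$-torsion, then $\cod(\cA_e,f)>\mu_I(f)$.
\end{prop}

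\begin{proof}
Let $y\in X$ be a point over which $f_u$ is stable. The unfolding is trivial near $y$, so $du$ maps $\Derlog(X)_y$ onto $\cO_y^r$. A stable multigerm is a product of stable monogerms, and these are weighted homogeneous here. Hence there is a vector field $\epsilon'$ near $y$ with $du(\epsilon')=0$ and $\epsilon'G=G$. Subtracting multiples of $\epsilon'$ shows that $M_y=0$.

For $y\notin X$, the map $\delta\mapsto\delta G$ identifies $M_y$ with the quotient of $\cO_y$ by the derivatives of $G$ along the fibres of $u$. Near the origin $G|_{u=0}$ has no critical points outside $X$, and $f$ is stable away from the origin. This proves (i).

For general $u$ the fibre of $M$ is supported outside $X$. It is the sum of the Jacobian algebras of the restriction of $G$ at its critical points outside $X$. By Siersma's theorem \cite{Si} its dimension is $\mu_I(f)$, which gives (ii). Finally, by Damon's theorem \cite{Da}, $\cod(\cA_e,f)$ is the dimension of $\cO_Y^r/(du(\Derlog X)+u\cO_Y^r)$. This is the quotient of $M/uM$ by the multiples of $du(\epsilon)$.
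\end{proof}

We shall often use the following standard fact. If $\pd\cG\le h$ and $\Sigma$ has codimension at least $e$, then the local cohomology sheaves $\cH^i_\Sigma(\cG)$ vanish for $i<e-h$.

\begin{thm}\label{criterion}
Let $f$ be admissible.

(i) If {\rm(T)} holds for $p\le n-1$, then $M$ is free over $\cO_r$.

(ii) Suppose that $n\ge3$, that {\rm(T)} holds for $p\le n-2$, and that $\Sigma\subset Y$ is a closed analytic subset of codimension at least $n+1$. Then $\cH^2_\Sigma(\Omega^{n-1}(\log X))$ embeds in $\cH^0_\Sigma(M)$.
\end{thm}

\begin{proof}
Let $\Omega_0^p\subset\Omega^p(\log X)$ be the kernel of contraction with $\epsilon$. It is reflexive, and
\[
\Omega^p(\log X)=\Omega^p_0\oplus\frac{dG}{G}\wedge\Omega_0^{p-1}.
\]
For a volume form $\Omega$ on $Y$, contraction with $\epsilon\rfloor\Omega/G$ gives isomorphisms
\begin{equation}\label{contract}
(\Lambda^j\cD)^{**}\cong\Omega_0^{N-1-j}.
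\end{equation}
Indeed both sides are reflexive, and the claim is clear outside the singular locus of $X$.

Stability gives an exact sequence
\[
0\to\Derlog(X)\to\theta_Y\to F_*\big(\theta_F/tF(\theta_Z)\big)\to0 .
\]
The map $tF$ is injective and $\pd F_*\cO_Z=1$. So the last term has projective dimension at most $2$, and $\pd\cD\le1$.

Take the double dual of the Buchsbaum--Rim complex \cite[A2.6]{Ei} of $du:\cD\to\cO_Y^r$. By \eqref{contract} its terms are $K_0=\cO_Y^r$, $K_1=\cD$ and
\[
K_{j+2}=(\Lambda^{r+1+j}\cD)^{**}\otimes S^j\bC^r\cong\Omega_0^{n-1-j}\otimes S^j\bC^r,\qquad 0\le j\le n-1 .
\]
Where $du$ is surjective it splits, and the complex is split exact. So the homology of $K_\bullet$ is supported in codimension at least $n+1$.

Assume (T) for $p\le n-2$. Then $\pd K_i\le n+1-i$ for $i\ge3$, while $K_1$ and $K_2$ are reflexive. At any prime of height at least $n+1$, the module $K_i$ therefore has depth at least $i$. By the acyclicity lemma \cite{PS}, $K_\bullet$ is a resolution of $M$.

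In case (i) we have $\pd K_i\le n+1-i$ for all $i$. Hence $\pd M\le n+1$, so $M$ is zero or has depth $r$, and it is free over $\cO_r$.

In case (ii) both $\Omega_0^{n-2}$ and the image of $K_3\to K_2$ have projective dimension at most $n-2$, so $\cH^2_\Sigma$ vanishes on them. Hence $\cH^2_\Sigma(\Omega^{n-1}(\log X))=\cH^2_\Sigma(K_2)$ embeds in $\cH^2_\Sigma(\ker du)$. The latter is $\cH^0_\Sigma(M)$, because $K_0$ and $K_1$ have no local cohomology along $\Sigma$ in degrees $\le2$.
\end{proof}

\section{Residues and the Hilbert schemes $H_k$}

In \S\S 3--5, $F:Z\to Y$ is a small representative of a stable multigerm of corank at most two, with $\dim Y=N=\dim Z+1$ and image $X$. Let $\Sigma_2\subset Y$ be the image of the set of points of corank two. It has codimension $7$. Let $j:Y'=Y\setminus\Sigma_2\to Y$ be the inclusion.

Put $V=\bC^2$ and $W=\bC^3$. We can write $Z=\{\phi=0\}\subset U\times Y$, where $U\subset V$ is a union of small balls, $\phi:U\times Y\to W$ is a submersion and $F$ is the projection. For $y\in Y$ with scheme-theoretic fibre $Z_y$, let $T^1_y$ be the cokernel of $d_x\phi:V\otimes\cO_{Z_y}\to W\otimes\cO_{Z_y}$. Stability of $F$ means that
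\begin{equation}\label{KS}
\text{the map $T_yY\to T^1_y$ induced by $d_y\phi$ is surjective.}
\end{equation}

The Hilbert scheme $\Hilb^k$ of length $k$ subschemes of $V$ is smooth of dimension $2k$ and has trivial canonical bundle. The fibres of its projective morphism to the symmetric product have dimension at most $k-1$ \cite{Fo,Br}. Let $\cT$ be the tautological bundle, with fibre $\cO_\zeta$ at $\zeta$, and put $\cO(1)=\det\cT$. The trace splits $\cT$ as $\cO\oplus\cT_0$. Let $B$ be the divisor of non-reduced subschemes. By \cite{St}, the natural map $V\otimes\cT\to T_{\Hilb^k}$ is an isomorphism onto the sheaf of vector fields tangent to $B$.

The function $\phi$ defines a section of $W\otimes\cT$ over $\Hilb^k(U)\times Y$. Its zero scheme
\[
H_k=\{(\zeta,y):\zeta\subset Z_y\}
\]
has a projective morphism $\rho:H_k\to Y$ with fibres of dimension at most $k-1$. By \eqref{KS} the section is transverse to zero, and this is so already in the directions tangent to $B$. Hence $H_k$ is smooth of dimension $N-k$ (or empty), with canonical bundle $\cO(3)$. Moreover $\cL:=\Omega^1_{H_k}(\log B)$ is a vector bundle, with the presentation
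\begin{equation}\label{L}
0\to W^*\otimes\cT^*\xrightarrow{\ d\phi\ }(V^*\otimes\cT^*)\oplus\rho^*\Omega^1_Y\to\cL\to0 .
\end{equation}
We put
\[
\cF_k^q=\Lambda^q\cL\otimes\cO(1).
\]
Thus $\cF_0^q=\Omega_Y^q$ and $\cF^q_1=\Omega^q_Z$. Since $\det\cL=\cO(1)$, the Serre dual of $\cF^q_k$ is
\begin{equation}\label{dual}
\Lambda^q\cL^*\otimes\cO(2)\cong\cF_k^{N-k-q}.
\end{equation}

Over $Y'$ let $D^k\subset Z^k$ be the closure of the set of $k$-tuples of distinct points with the same image. It is smooth \cite{MM}, and its quotient by the symmetric group is $\rho^{-1}(Y')$.

\begin{lem}\label{small}
(i) The set $\rho^{-1}(\Sigma_2)$ has codimension at least $3$ in $H_k$.

(ii) Over $Y'$ the map $\rho$ is finite, and $\rho_*\cF_k^q$ is the direct image of the sheaf of alternating holomorphic $q$-forms on $D^k$.
\end{lem}

\begin{proof}
(i) Add to $\phi$ a variable polynomial map $V\to W$ of degree at most $k+2$. This gives an unfolding of $F$, which is trivial, so $H_k$ only acquires a smooth factor. Now $H_k$ is open in an affine bundle over $\Hilb^k(U)$, and for $x\in U$ the $1$-jet of $\phi$ at $x$ is constrained only by $\phi|_\zeta=0$. Suppose that $Z_y$ has embedding dimension two at $x$. If $x\notin\zeta$, this happens in codimension $9-2$. If $x$ is a reduced point of $\zeta$, it happens in codimension $6$. If $\zeta$ has embedding dimension one at $x$, it happens in codimension at least $1+3$. Finally, the punctual Hilbert scheme of length $m$ is irreducible of dimension $m-1$, and its general point is curvilinear \cite{Br}. So the subschemes $\zeta$ with a point of embedding dimension two, and hence of length $m\ge3$, have codimension at least $3$.

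(ii) A curvilinear scheme has finitely many subschemes. The covering $D^k\to\rho^{-1}(Y')$ is simply branched along $B$, and its alternating functions form the line bundle $\det\cT$, generated by Vandermonde determinants. For the double covering $s=t^2$ the anti-invariant $q$-forms are $t\cdot\Omega^q(\log s)$. This proves the claim in codimension one, and both sheaves are reflexive on $\rho^{-1}(Y')$.
\end{proof}

At a point where $X$ consists of exactly $k$ transverse smooth sheets, a form $\omega\in\Omega^p(\log X)$ has an iterated Poincar\'e residue. It changes by the sign of the permutation when the sheets are reordered. So we obtain an alternating $(p-k)$-form $\res_k\omega$ on a dense open subset of $D^k$. Define
\[
\cW^p_k=\{\omega\in\Omega^p(\log X):\res_{k+1}\omega=0\},\qquad \cW^p_{-1}=0 .
\]
Then $\Omega_Y^p=\cW^p_0\subset\cW^p_1\subset\dots\subset\cW_p^p=\Omega^p(\log X)$. As $\Omega^p(\log X)$ is reflexive, we have $\cW^p_k=j_*(\cW^p_k|_{Y'})$.

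\begin{prop}\label{residue}
Over $Y'$ the residues give exact sequences
\begin{equation}\label{gr}
0\to\cW^p_{k-1}\to\cW^p_k\to\rho_*\cF_k^{p-k}\to0,\qquad 0\le k\le p.
\end{equation}
For $k=1$ the sequence is exact on all of $Y$. If $\omega_1,\dots,\omega_k$ are sections of $\cW_1^\bullet$ with residues $\alpha_1,\dots,\alpha_k$, then $\omega_1\wedge\dots\wedge\omega_k$ lies in $\cW_k^\bullet$, and its residue is, up to sign, the antisymmetrization of ${\rm pr}_1^*\alpha_1\wedge\dots\wedge{\rm pr}_k^*\alpha_k$.
\end{prop}

\begin{proof}
Outside the image of the critical set, which has codimension $3$, the divisor $X$ has normal crossings and $0\to\Omega^p_Y\to\cW_1^p\to F_*\Omega_Z^{p-1}\to0$ is exact. The sequence stays exact across this set, because $\Omega_Y^p$ has no local cohomology along it in degrees $\le2$. The statement on products is checked at normal crossing points.

Next we show that $\res_k\omega$ is holomorphic on $D^k$ for $\omega\in\cW^p_k$. It suffices to do so in codimension one. A stable multigerm of corank one with local multiplicities $m_i$ occurs in codimension $\sum(2m_i-1)$. So only two kinds of points need attention.

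At a point with $k+1$ transverse sheets, $\res_k\omega$ has at most a logarithmic pole, and its residue $\res_{k+1}\omega$ vanishes.

At a point with a cross-cap and $k-2$ transverse sheets, $X$ is a product. This reduces us to $k=2$ and $G=z^2-x^2y$ in $\bC^3$. Here $D^2$ has a coordinate $t$ with $y=t^2$. The module $\Omega^3(\log X)$ is generated by $dx\wedge dy\wedge dz/G$, whose double residue is $\pm dt$. The module $\Omega^2(\log X)$ consists of the contractions of this form with $\Derlog(X)$. These vector fields are tangent to the double line and vanish at the origin, so they induce holomorphic vector fields on $D^2$. Hence all double residues are holomorphic.

It remains to prove surjectivity. Since $D^k$ is a submanifold of $Z^k$, its forms are generated over $\cO_Y$ by products ${\rm pr}_1^*\alpha_1\wedge\dots\wedge{\rm pr}_k^*\alpha_k$. Every alternating form is therefore a sum of residues of products.
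\end{proof}

\begin{thm}\label{extend}
Let $l\le p$, and suppose that $R^i\rho_*\cF_k^{p-k}=0$ for all $i>0$ and $k\le l$. Then $R^1j_*(\cW_l^p|_{Y'})=0$, and the sequences \eqref{gr} with $k\le l$ are exact on $Y$. If moreover $R^i\rho_*(\Lambda^{p-k}\cL^*(2))=0$ on $H_k$ for $i>e_k$, then
\[
\pd\cW^p_l\le\max_{k\le l}\,(k+e_k).
\]
\end{thm}

\begin{proof}
By Lemma \ref{small}, a vector bundle $\cF$ on $H_k$ satisfies
\begin{equation}\label{compare}
R^ij_*(\rho_*\cF|_{Y'})=R^i\rho_*\cF,\qquad i=0,1 .
\end{equation}
Applying $j_*$ to \eqref{gr} gives the first assertion by induction on $k$. By Grothendieck duality,
\[
\mathcal Ext^{k+i}_Y(\rho_*\cF_k^{p-k},\cO_Y)\cong R^i\rho_*(\Lambda^{p-k}\cL^*(2)),
\]
which gives the second.
\end{proof}

\section{Germs of nodal type}

The ideals of finite colength in $\bC\{x_1,x_2\}/(x_1x_2)$ are $(x_1^a,x_2^b)$ and $(x_1^a+\lambda x_2^b)$ with $\lambda\neq0$. So there are finitely many quotient algebras of each length, and all are weighted homogeneous. Being of nodal type is an open condition, since the deformations of a node have at worst nodes. A stable unfolding of a germ of nodal type therefore has finitely many stable types. By Sard's theorem, every $\cA$-finite germ of nodal type is admissible.

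\begin{thm}\label{nodal}
If the stable germ $F$ is of nodal type, then $R^i\rho_*\cF_k^q=0$ for all $i>0$ and all $k,q$. Consequently {\rm(T)} holds for all $p$.
\end{thm}

\begin{proof}
The second statement follows from the first, from \eqref{dual} and from Theorem \ref{extend} with $e_k=0$.

A stable multigerm is a product of stable monogerms. Accordingly $H_k$ is a disjoint union of products of the spaces $H_{k_i}$ of these monogerms, with $\sum k_i=k$, and $\bigoplus_q\cF^q_k$ is the exterior tensor product of the corresponding bundles. By the K\"unneth formula we may assume that $F$ is a monogerm. We may also assume that it has corank two and that $k\ge2$, since otherwise $\rho$ is finite. By the Morse lemma with parameters we can arrange that the first component of $\phi$ is $x_1x_2-t(y)$, with $t(0)=0$.

Let $\cH\subset\Hilb^k\times\bC$ consist of the pairs $(\zeta,t)$ with $\zeta\subset\{x_1x_2=t\}$. The map
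\begin{equation}\label{node}
\cT\oplus\cT\oplus\cO\to\cT,\qquad(\xi_1,\xi_2,\tau)\mapsto x_2\xi_1+x_1\xi_2-\tau
\end{equation}
is surjective, so $\cH$ is smooth of dimension $k+1$. Let $\cL'$ be the dual of the kernel of \eqref{node}. By \eqref{L}, the bundle $\cL$ is a quotient of the sum of the pull-back of $\cL'$ and a trivial bundle. Let $C\subset\cH$ be the subscheme defined by $t$ and by the functions $\tr(x_1^i)$, $\tr(x_2^i)$, $1\le i\le k$. We need the following lemma.

\begin{lem}\label{chain}
The scheme $C$ is a reduced chain $C_1\cup\dots\cup C_{k-1}$ of smooth rational curves, and $H^1(C,\Lambda^a\cL'(1))=0$ for all $a$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{chain}]
Let the $k$-th roots of unity act on $V$ by $(\omega x_1,\omega^{-1}x_2)$. The closure $\cS\subset\Hilb^k$ of the set of free orbits is the minimal resolution of the $A_{k-1}$ singularity \cite{IN}, and it lies in $\cH$. Its exceptional curve $C_m$ consists of the ideals
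\[
(x_1x_2,\ \lambda x_1^m-\mu x_2^{k-m},\ x_1^{m+1},\ x_2^{k-m+1}),\qquad(\lambda:\mu)\in\bP^1 .
\]
By the list above, these are all the points of $C$.

The traces with $i<k$ vanish on $\cS$. The torus of diagonal matrices has the fixed points $(x_1x_2,x_1^{a+1},x_2^{b+1})$, $a+b=k-1$, on $C$. At such a point the $k-1$ functions $\tr(x_1^i)$, $i\le a$, and $\tr(x_2^i)$, $i\le b$, have independent differentials. To see this, restrict them to the family of ideals $(x_1x_2,\,x_1g(x_1),\,x_2h(x_2))$ with $g,h$ monic of degrees $a,b$, where they are the power sums of the roots of $g$ and $h$. So the traces with $i<k$ generate the ideal of $\cS$ in $\cH$ near the fixed points, and by invariance along all of $C$. On $\cS$ the functions $t$, $\tr(x_1^k)$, $\tr(x_2^k)$ generate the pull-back of the maximal ideal of the singular point. This is the ideal of the fundamental cycle, which is reduced.

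On $C$ the bundle $\cT$ splits by characters into line bundles $T_0=\cO,T_1,\dots,T_{k-1}$. For $0<m<k$ the bundle $T_m$ is generated by $x_1^m$ and $x_2^{k-m}$, and it has degree $1$ on $C_m$ and degree $0$ on the other components. Put $T_k=\cO$. The map \eqref{node} splits into surjections $T_{m+1}\oplus T_{m-1}\to T_m$, for $0<m<k$, and $T_1\oplus T_{k-1}\oplus\cO\to\cO$. Hence $\cL'|_C=L_0\oplus\dots\oplus L_k$ with
\[
L_0=T_1^{-1},\qquad L_m=T_m\otimes T_{m-1}^{-1}\otimes T_{m+1}^{-1}\quad(0<m<k),\qquad L_k=T_{k-1}^{-1}.
\]
So $\Lambda^a\cL'(1)|_C$ is a sum of line bundles $L=\bigotimes L_m^{e_m}\otimes\cO(1)$ with $e_m\in\{0,1\}$, and
\[
\deg L|_{C_m}=1+e_m-e_{m-1}-e_{m+1}\ge-1 .
\]
On a subchain $C_\alpha\cup\dots\cup C_\beta$ with $\alpha<\beta$ the total degree is
\[
(\beta-\alpha+1)-e_{\alpha-1}-e_{\beta+1}-\sum_{\alpha<m<\beta}e_m\ \ge\ 0 .
\]
A non-zero section of $\omega_C\otimes L^{-1}$ would give, on a connected component $C'$ of its support, a section of $\omega_{C'}\otimes L^{-1}$ with finitely many zeros. This would force $\deg L|_{C'}\le-2$. Hence $H^1(C,L)=0$.
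\end{proof}

We return to the theorem. Let $\Phi\subset H_k$ be defined by the coordinates of $Y$ and the above traces. It is a closed subscheme of $C$ with support $\rho^{-1}(0)$. So $R^i\rho_*$ vanishes at the origin for $i\ge2$, and $R^1\rho_*$ is right exact there. The sheaf $\cF^q_k|_\Phi$ is a quotient of a sum of sheaves $\Lambda^a\cL'(1)|_C$, so $H^1(\Phi,\cF_k^q|_\Phi)=0$. By right exactness this group is the quotient of $(R^1\rho_*\cF^q_k)_0$ by the equations of $\Phi$. These lie in the Jacobson radical of $(\rho_*\cO_{H_k})_0$, and Nakayama's lemma completes the proof.
\end{proof}

Together with Theorem \ref{criterion} and Proposition \ref{module} this gives

\begin{cor}\label{cor-nodal}
Every $\cA$-finite germ $(\bC^n,S)\to(\bC^{n+1},0)$ of nodal type satisfies {\rm(M)}.
\end{cor}

\section{Forms of degree at most six}

In general the fibres of $\rho$ have higher dimension, and we use a vanishing theorem on $\Hilb^k$.

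\begin{lem}\label{nested}
Let $t\in\{0,1\}$ and $0\le m\le 2t+2$. Then, for all $k$,
\[
H^i(\Hilb^k,(\cT^*)^{\otimes m}(t))=0\qquad\text{for } i>\max(0,m-1-t).
\]
\end{lem}

\begin{proof}
We use induction on $m$, and may assume $k\ge2$. For $m=0$ the claim follows from the Kawamata--Viehweg theorem. Indeed the canonical bundle is trivial, $\cO(t)$ is globally generated, and $\Hilb^k$ is projective and birational over an affine variety.

Consider the nested Hilbert scheme with its projections
\[
\Hilb^{k-1}\times V\xleftarrow{\ \sigma\ }\Hilb^{k-1,k}\xrightarrow{\ \pi\ }\Hilb^k .
\]
It is smooth of dimension $2k$ \cite{Ch}. The map $\sigma$ identifies it with $\bP(\cI)$, where $\cI$ is the ideal of the universal family \cite{ES}. The tautological line bundle $\cN$ fits into
\begin{equation}\label{flag}
0\to\cN\to\pi^*\cT\to\sigma^*\cT\to0 .
\end{equation}
Take a locally free resolution $0\to A\to A'\to\cI\to0$. Then $\bP(\cI)\subset\bP(A')$ is the zero scheme of a regular section of $A^*\otimes\cN$. By adjunction its canonical bundle is $\cN^{-1}$. The Koszul complex shows that $R\sigma_*\cN^e$ is the $e$-th symmetric power of the complex $[A\to A']$, for $e\ge0$. By duality, $R\sigma_*\cN^{-1-e}$ is a direct summand of the derived tensor power $(\cI^\vee)^{\otimes e}$ of the derived dual of $\cI$. In particular $R\sigma_*\cO=R\sigma_*\cN^{-1}=\cO$.

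The structure sheaf of the universal family has the Koszul resolution $\cT\to\cT^{\oplus2}\to\cT$ on $\Hilb^{k-1}\times V$. So $\cI^\vee$ is represented by a complex
\[
\cT^*\to(\cT^*)^{\oplus2}\oplus\cO\to\cT^*
\]
in degrees $-1,0,1$. Therefore $(\cI^\vee)^{\otimes e}$ is represented by a complex in degrees $\le e$ whose terms are sums of bundles $(\cT^*)^{\otimes e'}$ with $e'\le e$.

The map $\pi$ factors through a resolution of the universal family over $\Hilb^k$, and this family has rational singularities \cite{So}. Hence $R\pi_*\cN^{-1}=\cT^*$. For $m\ge1$ the cohomology in question is thus that of $\cN^{-1}\otimes\pi^*((\cT^*)^{\otimes(m-1)}(t))$. By \eqref{flag} this bundle is filtered with quotients
\[
\cN^{t-1-h}\otimes\sigma^*\big((\cT^*)^{\otimes(m-1-h)}(t)\big),\qquad 0\le h\le m-1 .
\]
If $h\le t$, the direct image under $\sigma$ is $(\cT^*)^{\otimes(m-1-h)}(t)$, and induction applies. If $h>t$, it is a summand of a complex in degrees $\le h-t\le m-1-t$. The terms of this complex are sums of bundles $(\cT^*)^{\otimes m'}(t)$ with $m'\le m-1-t\le t+1$. By induction they have no higher cohomology, and the claim follows.
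\end{proof}

For a vector bundle $\cG$ on $\Hilb^k$ let $\reg\cG$ be the least $e\ge0$ such that
\[
H^i(\Hilb^k,\cG\otimes(\cT^*)^{\otimes m})=0\qquad\text{for all } m\ge0,\ i>m+e .
\]
Since $H^i$ vanishes for $i\ge k$, only the values $m\le k-2$ matter. These vanishings are statements about higher direct images over the symmetric product, so they persist on $\Hilb^k(U)\times Y$. The structure sheaf of $H_k$ has the Koszul resolution $\Lambda^\bullet(W^*\otimes\cT^*)$. Hence
\begin{equation}\label{koszul}
\reg\cG=0\quad\Longrightarrow\quad R^i\rho_*\big(\cG\otimes(\cT^*)^{\otimes b}\big)=0\ \text{ on $H_k$, for } i>b .
\end{equation}

\begin{prop}\label{regular}
(i) $\reg\Lambda^a(V^*\otimes\cT^*)(1)=0$ if $k+a\le6$ or $k\le2$.

(ii) $\reg\cO(2)=\reg\cT(2)=0$ if $k\le6$, and $\reg\cT^{\otimes2}(2)=0$ if $k\le4$.
\end{prop}

\begin{proof}
(i) Suppose that $a\le2$ and $k+a\le6$. For $m\le k-2$ we have $a+m\le4$, and Lemma \ref{nested} gives $H^i((\cT^*)^{\otimes(a+m)}(1))=0$ for $i>m$. In general $\Lambda^a(V^*\otimes\cT^*)$ is a sum of bundles $\Lambda^{a'}(V^*\otimes\cT_0^*)$ with $a'\le\min(a,2k-2)$. The only case left is $k=a'=3$. Here $\Lambda^3(V^*\otimes\cT_0^*)(1)\cong(\cT_0^*)^{\oplus2}$, and we apply Lemma \ref{nested} with $t=0$.

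(ii) The space $E$ of polynomials of degree less than $k$ generates $\cT$. The Eagon--Northcott complex of $E\otimes\cO\to\cT$ is a left resolution of $\cO(1)$, with a sum of copies of $S^h\cT^*$ in position $h$. The Buchsbaum--Rim complex is a left resolution of $\cT$, with a trivial bundle in position $0$ and a sum of copies of $S^h\cT^*(-1)$ in position $h+1$ \cite[A2.6]{Ei}. Hence
\[
\reg\cG(1)\le\reg\cG,\qquad\reg(\cG\otimes\cT)\le\max\big(\reg\cG,\ \reg\cG(-1)-1\big).
\]
For $k\le6$ we have $\reg\cO(1)=0$ by (i), so $\reg\cO(2)=\reg\cT(2)=0$. For $k\le4$ we have $\reg\cO\le2$, since $\cO$ has no higher cohomology and $H^i=0$ for $i\geq4$. Then $\reg\cT(1)\le1$ and $\reg\cT^{\otimes2}(2)=0$.
\end{proof}

\begin{thm}\label{six}
Let $F$ be stable of corank at most two. Then $R^i\rho_*\cF^q_k=0$ for $i>0$ whenever $k+q\le6$ or $k\le2$. Moreover {\rm(T)} holds for $p\le6$, and $\pd\cW_2^p\le2$ for all $p\ge2$.
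\end{thm}

\begin{proof}
By \eqref{L}, the bundle $\cF^q_k$ has a left resolution with the term
\[
S^b(W^*\otimes\cT^*)\otimes\Lambda^{q-b}\big((V^*\otimes\cT^*)\oplus\rho^*\Omega_Y^1\big)(1)
\]
in position $b$. By Proposition \ref{regular}(i) and \eqref{koszul}, this term has no direct images in degrees greater than $b$. This proves the vanishing. The bound for $\cW_2^p$ follows from \eqref{dual} and Theorem \ref{extend}.

To obtain (T) from Theorem \ref{extend} we must show that $R^i\rho_*(\Lambda^q\cL^*(2))=0$ for $i>q$ and $k+q\le6$. This is clear for $q\ge k-1$. In the remaining cases $q\le1$ or $(k,q)=(4,2)$. By the dual of \eqref{L}, the bundle $\Lambda^q\cL^*(2)$ has a right resolution of length $q$ by sums of direct summands of bundles $\cT^{\otimes a}(2)$, $a\le q$. These have no higher direct images, by Proposition \ref{regular}(ii) and \eqref{koszul}.
\end{proof}

Theorem \ref{criterion} and Proposition \ref{module} now give

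\begin{cor}\label{cor-seven}
For $n\le7$, every $\cA$-finite germ $(\bC^n,S)\to(\bC^{n+1},0)$ of corank at most two satisfies {\rm(M)}.
\end{cor}

\section{A stable image for which (T) fails}

Let $P_d$ be the space of homogeneous polynomial maps $V\to W$ of degree $d$. Put
\[
c=(x_1^2x_2,\ x_1x_2^2,\ x_1^3+x_2^3)\in P_3,\qquad Y=P_0\oplus P_1\oplus P_2\cong\bC^{18},
\]
and $\phi(x,y)=c(x)+y(x)$. The projection $F:Z=\{\phi=0\}\to Y$ is finite, because $c^{-1}(0)=\{0\}$. It is equivariant for the $\bC^*$-action in which $x$ has weight $1$ and the coordinates on $P_d$ have weight $3-d$. Thus $\phi$ and $W^*$ have weight $3$.

The algebra $Q=\bC[x_1,x_2]/(c)$ has Hilbert function $(1,2,3,1)$. In $W\otimes Q$ we have
\[
x_1\partial_2c=(x_1^3,0,0),\qquad x_2\partial_1c=(0,x_2^3,0),\qquad x_1\partial_1c=(0,0,3x_1^3),
\]
and these elements span the part of degree three. So \eqref{KS} holds at the origin, and by homogeneity $F$ is stable everywhere.

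From now on we work with algebraic sheaves. The results of the previous sections carry over, since analytification is faithfully flat and commutes with projective direct images.

Let $\Sigma\subset Y$ be the closed set over which $F$ is not of nodal type. At a corank two point that is not of nodal type, the quadratic part of $\phi$ is a square times a vector of $W$. Such maps form a $4$-dimensional subset of the $9$-dimensional space $P_2$. So $\Sigma$ has codimension at least $7+5=12$.

\begin{thm}\label{wild}
The graded module $H^2_\Sigma(Y,\Omega^7(\log X))$ is non-zero.
\end{thm}

We first construct a class on the triple point space. Then we show that it is not cancelled by the higher multiple point spaces.

\begin{prop}\label{class}
The group $H^1(H_3,\cF_3^4)$ contains a non-zero element of weight $3$.
\end{prop}

\begin{proof}
Polynomials of degree at most two generate $\cT$ on $\Hilb^3$. So \eqref{L} defines a vector bundle $\cL$ on all of $A=\Hilb^3\times Y$. Let $\cF=\Lambda^4\cL(1)$ on $A$, and let $\cI$ be the ideal of $H_3$ in $A$. Coherent sheaves on $A$ have no cohomology in degrees $\ge3$, so $H^2$ is right exact.

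The bundle $\cF$ is a quotient of a sum of bundles $\Lambda^a(V^*\otimes\cT_0^*)(1)$, $a\le4$. For $a\le3$ these have no $H^2$, by Proposition \ref{regular}. For $a=4$ we get $\cO(-1)$, a direct summand of $(\cT^*)^{\otimes2}$, which has no $H^2$ by Lemma \ref{nested}. Hence $H^2(A,\cF)=0$, and $H^1(H_3,\cF_3^4)$ maps onto $H^2(A,\cI\otimes\cF)$.

Let $\bF$ be the surface of flags $\zeta_2\subset\zeta_3$ of subschemes of lengths $2$ and $3$ supported at $0\in V$. The scheme $\zeta_2$ is given by a line $\ell\subset V$, and $\zeta_3$ by a one-dimensional quotient $\cN$ of
\[
I_{\zeta_2}/\fm I_{\zeta_2}=\ell^\perp\oplus\ell^{-2}.
\]
So $\bF$ is a $\bP^1$-bundle over $\bP(V)$. We have $\omega_{\bP(V)}=\ell\otimes\ell^\perp$ and $\ell^\perp=\ell\otimes\det V^*$. Therefore, equivariantly,
\[
\omega_\bF=\cN^{-2}\otimes\ell\otimes(\det V^*)^2,\qquad\det\cT=\ell^{-1}\otimes\cN .
\]
As $c$ vanishes on every $\zeta_3$, there is a map $\nu:\bF\to H_3$, $\nu(\zeta_2\subset\zeta_3)=(\zeta_3,0)$. It is birational onto its image.

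On $\bF$ the bundle $\cT_0$ is the maximal ideal of $\cO_{\zeta_3}$. The derivatives of $c$ lie in $\fm^2$, so $d_x\phi$ annihilates $V\otimes\cT_0$. Hence $\nu^*\cL$ maps onto the rank four bundle $V^*\otimes\cT_0^*$, and $\nu^*\cF$ maps onto $(\det V^*)^2\otimes(\det\cT)^{-1}$. Also $\nu^*\cI=W^*\otimes\cT^*$ maps onto $W^*\otimes\cN^{-1}$. Multiplying, we obtain an equivariant surjection
\[
\nu^*(\cI\otimes\cF)\to W^*\otimes\omega_\bF .
\]
The adjoint map $\cI\otimes\cF\to W^*\otimes\nu_*\omega_\bF$ has a cokernel supported in dimension at most one, and $R^1\nu_*\omega_\bF$ has finite support. So $H^2(A,\cI\otimes\cF)$ maps onto $W^*\otimes H^2(\bF,\omega_\bF)=W^*$, which has weight $3$.
\end{proof}

\begin{prop}\label{lift}
Every section of weight $3$ of $\Omega^7(\log X)/\cW^7_3$ over $Y'$ lifts to a section of $\Omega^7(\log X)$.
\end{prop}

\begin{proof}
We use the following remark. Let $\bC^*$ act on a reduced variety so that every orbit has a limit at $0$. Let $\cG$ be an equivariant vector bundle whose fibres at the fixed points have weights $\ge e$. Then $\cG$ has no sections of weight less than $e$, and a section of weight $e$ is determined by its restriction to the fixed locus. Indeed, the pull-back of $\cG$ along an extended orbit $\bC\to\overline{\bC^*h}$ is a graded free $\bC[t]$-module generated in weights $\ge e$.

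By \eqref{gr} and \eqref{compare}, we have to examine the sections of weight $3$ of $\cF_k^{7-k}$ on $H_k$, for $4\le k\le7$. Since $\rho$ is proper, every orbit in $H_k$ has a limit, and the fixed points are the graded quotients of $Q$ of length $k$. The multiplication $Q_1\times Q_2\to Q_3$ has rank two, so a quotient that is non-zero in degree three has length at least $6$. By \eqref{L}, the weights of $\cL$ at a fixed point are at least $1-d$, where $d$ is the top degree of the quotient.

For $k=5$ the Hilbert function is $(1,2,2)$. So $\cO(1)$ has weight $6$, and $\cF_5^2$ has weights $\ge4$. For $k=6$ the bundle $\cO(1)$ has weight $\ge8$, and $\cF^1_6$ has weights $\ge6$. For $k=7$ the weight is $11$. In these cases there are no sections of weight $3$.

Now let $k=4$. No fibre of $F$ contains a collinear subscheme of length $4$. Let $\cU\subset\Hilb^4$ be the open set of non-collinear subschemes. On $\cU$ the polynomials of degree at most two map onto $\cT$, with a kernel $\cK$ of rank two. So $H_4\to\cU$ is an affine bundle modelled on $\cK\otimes W$. The direct image of $\cF_4^3$ on $\cU$ is filtered with quotients
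\begin{equation}\label{pieces}
\Lambda^{3-b}(V^*\otimes\cT^*)(1)\otimes\Lambda^b(\cK^*\otimes W^*)\otimes S^e(\cK^*\otimes W^*).
\end{equation}
The lowest one, with $b=e=0$, consists of the forms pulled back from $\cU$.

Every orbit in $\cU$ has a limit in the fixed locus $\Pi\cong\bP^2$ of graded quotients with Hilbert function $(1,2,1)$. On $\Pi$ we have $\cT=\cO\oplus V^*\oplus\cO_\Pi(1)$, with weights $0,1,2$, and
\[
0\to\cK\to S^2V^*\otimes\cO_\Pi\to\cO_\Pi(1)\to0 .
\]
Thus $\cK^*\otimes W^*$ has weight $1$, and $\det\cT\cong\cO_\Pi(1)$ has weight $4$. The only part of negative weight in $V^*\otimes\cT^*$ is $\cO_\Pi(-1)^{\oplus2}$, of weight $-1$. So the first factor in \eqref{pieces} has weights $\ge2$, and its part of weight $2$ is a sum of copies of $\cO_\Pi(-1)$. For $b+e\ge1$ the bundle \eqref{pieces} therefore has weights $\ge3$, and its part of weight $3$ is a sum of copies of $\cK^*\otimes\cO_\Pi(-1)$. This bundle has no sections, by the dual of the sequence above.

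Hence a section of $\cF^3_4$ of weight $3$ is pulled back from $\cU$. It is an alternating $3$-form on $V^4$, regular outside the diagonals and the collinear configurations. These have codimension two, so the form is polynomial. It is then a sum of antisymmetrized products of polynomial forms on $V$. By Proposition \ref{residue} it is the residue of a global section of $\cW_4^7$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wild}]
By Theorem \ref{six} we have $\pd\cW_2^7\le2$. Since $\Sigma_2$ has codimension $7$, it follows that $H^2(Y',\cW^7_2)=0$. By \eqref{gr} and \eqref{compare}, the group $H^1(Y',\cW_3^7)$ therefore maps onto $H^1(H_3,\cF^4_3)$. By Proposition \ref{class} it contains a non-zero element of weight $3$. By Proposition \ref{lift} this element remains non-zero in
\[
H^1(Y',\Omega^7(\log X))=H^2_{\Sigma_2}(Y,\Omega^7(\log X)).
\]
This module is supported on $\Sigma$, by Theorems \ref{nodal} and \ref{extend}. The reflexive sheaf $\Omega^7(\log X)$ has no local cohomology along $\Sigma_2$ in degrees $0$ and $1$. So the module equals $H^2_\Sigma(Y,\Omega^7(\log X))$.
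\end{proof}

\section{Germs of corank two with $\cod(\cA_e,f)>\mu_I(f)$}

We keep the notation of \S 6. The translations of $V$ act freely on $Y$. Together with the Euler field they show that, away from the orbit of the origin, $F$ is locally a trivial unfolding of a stable germ from $\bC^{14}$ to $\bC^{15}$. These are nice dimensions. So $F$ has finitely many stable types, and all its local algebras are weighted homogeneous. The stable types define a finite stratification of $Y$. The tangent space of the stratum through $y$ is the kernel of the map \eqref{KS}.

Choose injective linear maps $\lambda_1:\bC^4\to P_2$ and $\lambda_2:\bC^2\to P_1$, and a homogeneous quadratic map $\gamma:\bC^4\to P_1$. Let $P_2'\subset P_2$ and $P_1'\subset P_1$ be complements of the images of $\lambda_1$ and $\lambda_2$. For $s\ge0$ choose
\[
g=(g_2,g_4):\bC^s\to P_2'\oplus P_1'\cong\bC^9,
\]
with $g_d$ homogeneous of degree $d$. Define $f_s:(\bC^{8+s},0)\to(\bC^{9+s},0)$ by
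\begin{equation}\label{fs}
f_s(x,a,b,z)=\Big(c(x)+\big[\lambda_1(a)+\lambda_2(b)+\gamma(a)+g(z)\big](x),\ a,\ b,\ z\Big),
\end{equation}
where $x\in\bC^2$, $a\in\bC^4$, $b\in\bC^2$ and $z\in\bC^s$. This germ has corank two. It is weighted homogeneous for the weights $2,2,4,1$ of $x,a,b,z$.

\begin{thm}\label{counter}
For every $s\ge0$ and general $\lambda_1,\lambda_2,\gamma,g$, the germ $f_s$ is $\cA$-finite and admissible, and
\[
\cod(\cA_e,f_s)>\mu_I(f_s).
\]
\end{thm}

\begin{proof}
The map $f_s$ is the pull-back of $F$ by
\[
\iota(w,a,b,z)=-w+\lambda_1(a)+\lambda_2(b)+\gamma(a)+g(z),\qquad w\in P_0=W.
\]
It is stable over a point precisely when the image of $d\iota$ maps onto $T^1_y$, that is, when $\iota$ is transverse to the stratum through $y$. We begin with the following lemma.

\begin{lem}\label{finite}
For general choices, $f_0$ and $f_s$ are stable away from the origin, and hence $\cA$-finite.
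\end{lem}

\begin{proof}[Proof of Lemma \ref{finite}]
Let $s=0$. At points with $a\ne0$, varying $w$, $\lambda_1$ and $\gamma$ gives a submersion onto $Y$. So the general $\iota$ is transverse to all strata there.

At points with $a=0$ we have $y\in P_0\oplus P_1$, and the image of $d\iota$ is $P_0\oplus\lambda_2(\bC^2)\oplus\lambda_1(\bC^4)$. Let $\Theta_0\subset\Theta_1\subset\Theta_2=T^1_y$ be the images of $P_0$, $P_0\oplus P_1$ and $Y$. Let $e_0,e_1,e_2$ be the dimensions of the successive quotients. Since $\Theta_2=\Theta_1+x_1\Theta_1+x_2^2\Theta_0$ and $x_1\Theta_0\subset\Theta_1$, we have
\begin{equation}\label{growth}
e_2\le e_0+e_1 .
\end{equation}
Recall that the linear maps from $\bC^m$ that fail to be onto an $e$-dimensional space, $1\le e\le m$, have codimension $m-e+1$.

Suppose first that $b\neq0$. Divide $P_0\times(P_1\setminus\{0\})$ into finitely many smooth $\bC^*$-invariant pieces, each contained in one stratum and with constant $e_0,e_1,e_2$. The tangent spaces of a piece map to zero in $T^1_y$, so its codimension is at least $e_0+e_1$. For general $\lambda_2$ the $5$-dimensional space $P_0\oplus\lambda_2(\bC^2)$ is transverse to all pieces. It therefore maps onto $\Theta_1$, and it meets a piece in a family of $\bC^*$-orbits of dimension at most $4-e_0-e_1$. For each such orbit, the maps $\lambda_1$ that are not onto $\Theta_2/\Theta_1$ have codimension at least $5-e_2$. By \eqref{growth} this exceeds the dimension of the family, so a general $\lambda_1$ avoids them all.

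Now suppose that $b=0$ and $w\ne0$. The cube roots of unity act freely on $Z_y$, so $T^1_y$ is a multiple of the regular representation. The spaces $P_0,P_1,P_2$ map to its three isotypic components. Hence $e_0=e_1=e_2=e$, say. The points of $P_0\setminus\{0\}$ with a given $e\geq1$ form a family of $\bC^*$-orbits of dimension at most $2-e$. For each orbit the bad maps $\lambda_2$ and $\lambda_1$ have codimensions $3-e$ and $5-e$. Again the general choice avoids them.

This settles $s=0$. For $s>0$, stability at points with $z=0$ follows from that of $f_0$. At points with $z\ne0$, varying $w,a,b$ and $g$ gives a submersion onto $Y$, so a general $g$ will do. The Mather--Gaffney criterion now gives $\cA$-finiteness.
\end{proof}

Every $y\in Y$ can be written uniquely as $-w+\lambda_1(a)+\lambda_2(b)+\gamma(a)+u$ with $u\in P_2'\oplus P_1'$. This exhibits $F$ as a weighted homogeneous stable unfolding of $f_0$, with $9$ parameters $u$. Likewise $F\times{\rm id}_{\bC^s}$ is a weighted homogeneous stable unfolding of $f_s$, with parameters $u-g(z)$. In both cases we take the weighted homogeneous equation $G$ of $X$ and a multiple $\epsilon$ of the Euler field, so that \eqref{euler} holds. The germs $f_s$ are admissible, by Sard's theorem and the first paragraph of this section.

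Let $M_s$ be the module of \S 2 for $f_s$. Apply Theorem \ref{criterion}(ii) to $f_0$, with $n=8$ and the set $\Sigma$ of \S 6. Its hypotheses hold by Theorem \ref{six} and because $\Sigma$ has codimension at least $12$. By Theorem \ref{wild}, the graded module $M_0$ contains a non-zero element $\xi$ supported in $\Sigma\subset X$.

For $F\times{\rm id}$ the module $\cD$ is generated by that of $F$ and by the fields $\partial/\partial z_i$. Hence $M_s$ is the quotient of $M_0\otimes\bC[z]$ by the submodule generated by the vectors $\partial g/\partial z_i$. These vanish at $z=0$, so $M_s/zM_s=M_0$. The image of $\xi$ in $M_s$ is therefore non-zero, and it is supported in $X\times\bC^s$. By Proposition \ref{module}(ii) it is a torsion element over the ring of parameters. The last statement of that proposition gives $\cod(\cA_e,f_s)>\mu_I(f_s)$.
\end{proof}

\begin{rem}
By \cite[Theorem 7.2]{FNP}, in the nice dimensions (M) holds for all germs of a given corank as soon as it holds for weighted homogeneous germs of that corank and of arbitrarily high multiplicity (in the sense defined there). So for $8\le n\le14$ the germs \eqref{fs} are not exceptional. Every $\cA$-finite weighted homogeneous monogerm of corank two and of sufficiently high multiplicity violates (M).
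\end{rem}

\begin{rem}
At a point of corank two, the quadratic parts of the equations of the local algebra either span a space containing a non-degenerate form, or span the square of a linear form, or vanish. In the first case (M) holds for all $n$, by Corollary \ref{cor-nodal}. In the last case it holds for $n\le7$ and fails in general for $n\ge8$. In the middle case it holds for $n\le7$, and we do not know what happens for $n\ge8$.
\end{rem}

\end{document}
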